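\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage, parskip}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\XC}{X_{\C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Hilb}{\textnormal{Hilb}}

\title{HARMONIC MORPHISMS, NULL GEODESICS AND ALGEBRAIC FOLIATIONS OF HYPERBOLIC MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a nonconstant harmonic morphism from a closed real, complex, quaternionic or Cayley hyperbolic manifold to a Riemannian manifold of dimension at least $3$ is a homothetic covering. Nothing is assumed about the fibers, the dilation or the critical points. For real hyperbolic manifolds and one-dimensional fibers, this goes back to a classification of Bryant. We use complex null geodesics to show that the horizontal distribution generates a foliation with algebraic leaves. We then rule out such foliations, singular or not, by combining a degree argument with o-minimality. We also discuss the sharpness of the hypotheses and pose some questions.
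\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation and previous results}
A \textit{harmonic morphism} is a smooth map $\phi:M^n\to N^m$ of Riemannian manifolds which pulls back local harmonic functions to harmonic functions. Throughout, $M$ and $N$ are connected. These maps are described by an overdetermined system:

\begin{theorem}[Fuglede \cite{Fu}, Ishihara \cite{Is}]\label{FI}
A map $\phi$ is a harmonic morphism if and only if it is harmonic and horizontally weakly conformal. The latter means that wherever $d\phi\neq0$, it maps the horizontal space $(\ker d\phi)^\perp$ conformally onto $TN$.
\end{theorem}

The conformal factor $\lambda$ is called the \textit{dilation}. If $m=n\geq3$, then $\lambda$ is constant \cite{Fu}, so the interesting case is $m<n$. We refer to the book of Baird and Wood \cite{BW} for the general theory.

Closed spherical and flat manifolds give many examples, such as the Hopf fibrations and the projections between tori. Symmetric spaces of noncompact type also give many; see Gudmundsson and Svensson \cite{GS} and Burstall \cite{Bu}. For their closed quotients, one meets the following existence problem.

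\begin{question}\label{mainq}
Can a closed hyperbolic $n$-manifold admit a nonconstant harmonic morphism to a manifold of dimension $m$, where $3\leq m<n$?
\end{question}

The closest earlier result concerns the case $m=n-1$.

\begin{theorem}[Bryant \cite{Br}]
Consider a submersive harmonic morphism with one-dimensional fibers on a manifold of constant curvature and dimension at least $4$. Locally, either the fibers are tangent to a Killing field, or they are geodesics orthogonal to a foliation by umbilical hypersurfaces.
\end{theorem}

Neither type descends to a closed hyperbolic manifold. Pantilie and Wood \cite{PW} extend Bryant's theorem to Einstein manifolds of dimension at least $5$. In another direction, the fibers of a harmonic morphism with constant dilation form a Riemannian foliation. Zeghib \cite{Z2} shows that closed negatively curved manifolds have no nontrivial Riemannian foliations, and Lytchak \cite{Ly} excludes singular ones. To our knowledge, Question \ref{mainq} has remained open for general fibers and general dilation.

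\subsection{A glimpse at fibers of higher dimension}
Three difficulties appear once the fibers have dimension at least $2$.
\begin{enumerate}
\item We have no local classification to inspect. We replace it by a weaker structure theorem, which says that $\phi$ has an algebraic horizontal distribution as long as one moves horizontally.
\item When $\lambda$ varies along the fibers, a geodesic which starts horizontally need not stay horizontal. So the geodesic flow of $M$, which is the main tool for Riemannian foliations, does not apply directly. However, \textit{complex null} geodesics do stay horizontal.
\item The map may have critical points. Then it need not be a fibration, and $N$ could be a sphere. All the foliations in the argument must therefore be allowed to have singularities.
\end{enumerate}

\subsection{Main theorem}
We call $M$ a \textit{rank one manifold} if its universal cover is a real, complex or quaternionic hyperbolic space, or the Cayley hyperbolic plane. We answer Question \ref{mainq} for all of them.

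\begin{theorem}\label{main}
Let $M$ be a closed rank one manifold and let $N$ be a smooth Riemannian manifold of dimension at least $3$. Every nonconstant harmonic morphism $M\to N$ is a finite covering with constant dilation.
\end{theorem}

For $m<n$, harmonicity is used only to obtain real analyticity. The underlying statement concerns umbilical analytic distributions. These are defined in Section \ref{defs}; they may be singular and need not be integrable.

\begin{theorem}\label{umb}
A closed rank one manifold of dimension $n$ has no umbilical analytic distribution of rank $m$ with $3\leq m<n$.
\end{theorem}

\begin{cor}\label{conf}
Let $M^n$ be a closed rank one manifold and let $3\leq m<n$. Then $M$ has no real-analytic conformal foliation of codimension $m$. Moreover, for every real-analytic metric in the conformal class of $M$, all harmonic morphisms to $m$-manifolds are constant.
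\end{cor}

\begin{rem}
The method needs the null cone in $\C^m$ to be irreducible, which means $m\geq3$. We do not treat maps to surfaces.
\end{rem}

\subsection{Geometry of the horizontal distribution}
A symmetric space $X$ of noncompact type lies in the real points of an affine variety $\XC$. We call a connected real-analytic submanifold of the real points of a variety \textit{algebraic} if its dimension equals the complex dimension of its Zariski closure. The first half of the proof is local.

\begin{theorem}\label{local}
Let $\Ho$ be an umbilical analytic distribution of rank at least $3$ on a domain in a rank one symmetric space $X$ of noncompact type. Let $\Pi$ be the orthogonal projection onto $\Ho$, and let $\W$ be the foliation generated by $\Ho$ under Lie brackets. If $x$ is regular for $\Ho$ and $\W$, then the plaque of $\W$ through $x$ is algebraic, and so is the graph of $\Pi$ over this plaque.
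\end{theorem}

We prove this in Section \ref{nullsec} by carrying algebraicity along chains of null geodesics. The idea of propagating information along chains of algebraic subvarieties comes from Webster \cite{We} and Baouendi, Ebenfelt and Rothschild \cite{BER} in CR geometry, and from Hwang and Mok \cite{HM} for rational curves.

\subsection{Topology and symmetry of foliations with algebraic leaves}
The second half is global and holds in any rank.

\begin{theorem}\label{global}
Let $M^n$ be a closed manifold covered by an irreducible symmetric space $X$ of noncompact type. Let $\W$ be an analytic foliation of $M$, possibly singular, of rank $r$ with $0<r<n$. Then there is no nonempty open set of regular points in $X$ in which all plaques of the lift of $\W$ are algebraic.
\end{theorem}

For real hyperbolic manifolds this excludes singular analytic foliations by pieces of round circles or spheres. It may be compared with Zeghib's theorem \cite{Z1} that closed hyperbolic $3$-manifolds have no continuous foliations by geodesics.

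In Section \ref{globalsec} we map $X$ to a Hilbert scheme by sending a point to its leaf. A degree argument, of the kind used by Gromov \cite{Gr} for essential manifolds, produces a noncompact fiber. This fiber gives infinitely many partial symmetries of the space of leaves, and o-minimality turns them into a continuous family. The last step is borrowed from proofs of the Ax--Lindemann theorem, such as that of Ullmo and Yafaev \cite{UY}, although we need no point counting.

\section{Harmonic Morphisms and Umbilical Distributions}
\subsection{Basic definitions}\label{defs}
\begin{defi}
An analytic distribution $\Ho$ of rank $m$ on a connected real-analytic manifold consists of a cover by connected open sets, each with a frame of $m$ real-analytic vector fields which are independent at some point. Two frames must have the same span wherever both are defined and independent. A point is regular if some frame is independent there. We call $\Ho$ an analytic foliation if it is involutive on the regular set.
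\end{defi}

The regular set is open and dense. On the domain of a frame, let $r$ be the largest dimension spanned at a point by the frame and its iterated brackets. This dimension is attained on an open dense set, so $r$ does not depend on the frame. Choosing $r$ such fields which are somewhere independent defines an analytic foliation $\W$ of rank $r$. We call it the \textit{foliation generated by} $\Ho$.

\begin{defi}
A distribution $\Ho$ on a Riemannian manifold is umbilical if, on the regular set, every local section $v$ of $\Ho^\perp$ satisfies
\begin{equation}\label{umbeq}
\langle\nabla_wv,w\rangle=c_v\langle w,w\rangle\quad\text{for all }w\in\Ho,
\end{equation}
for some function $c_v$.
\end{defi}

Equivalently, the Lie derivative of the metric along $v$ is proportional to the metric on $\Ho$. Thus the condition is conformally invariant. A foliation is \textit{conformal} if its normal distribution is umbilical.

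\begin{lem}\label{horiz}
Let $\phi:M\to N^m$ be a nonconstant harmonic morphism, where the metric of $M$ is real-analytic. Then the horizontal spaces form an umbilical analytic distribution of rank $m$.
\end{lem}
\begin{proof}
Take harmonic coordinates $y_1,\dots,y_m$ on $N$. The functions $f_i=y_i\circ\phi$ are harmonic, hence real-analytic. So the interior of $\{d\phi=0\}$ is closed, and it is empty because $\phi$ is nonconstant. By Theorem \ref{FI}, the fields $\nabla f_1,\dots,\nabla f_m$ are a basis of the horizontal space wherever $d\phi\neq0$. These are the required frames.

Let $v$ be vertical and let $w$ be the horizontal lift of a vector field on $N$. Then $[v,w]$ is vertical and $\lambda^2\langle w,w\rangle$ is constant along the fibers. Hence
\[
\langle\nabla_wv,w\rangle=\langle\nabla_vw,w\rangle=-v(\log\lambda)\langle w,w\rangle.\qedhere
\]
\end{proof}

\subsection{Complexification of a symmetric space}
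Let $X=G/K$ be an irreducible symmetric space of noncompact type, with $G$ the identity component of its isometry group and $\g=\mathfrak k\oplus\mathfrak p$. The Lie algebra $\g$ is simple. The stabilizer $K_x$ of a point $x$ is connected and acts irreducibly on $T_xX$.

Let $G_\C$ be the adjoint group of $\g\otimes\C$. Then $\XC=G_\C/K_\C$ is a smooth affine variety defined over $\R$, and $X$ is open in its real points. We fix a closed equivariant embedding $\XC\subset V$, defined over $\R$, into a representation of $G_\C$. The metric extends to an invariant complex bilinear metric $\langle\cdot,\cdot\rangle$ on $\XC$. Its geodesics are the translates of the curves $t\mapsto\exp(t\xi)K_\C$, where $\xi\in\mathfrak p_\C$ and $t\in\C$. A tangent vector $w$ is \textit{null} if $\langle w,w\rangle=0$.

\begin{lem}\label{nullalg}
If $X$ has rank one, the exponential map of $\XC$ restricts to a morphism of algebraic varieties on the set of null vectors.
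\end{lem}
\begin{proof}
The group $K$ is transitive on the unit sphere of $\mathfrak p$. So for $j\geq1$, the polynomial $\operatorname{tr}(\operatorname{ad}\xi)^j$ is zero or a multiple of a positive power of $\langle\xi,\xi\rangle$. Thus $\operatorname{ad}\xi$ is nilpotent when $\xi\in\mathfrak p_\C$ is null, and $\exp\xi$ is a polynomial in such $\xi$. The lemma follows by homogeneity.
\end{proof}

In Theorems \ref{umb} and \ref{global} we may pass to a finite cover. So we write $M=\Gamma\backslash X$ with $\Gamma\subset G$. By the Borel density theorem \cite{Bo}, $\Gamma$ is Zariski dense in $G_\C$. Since $M$ is closed, an analytic distribution on $M$ lifts and extends meromorphically to a connected $\Gamma$-invariant tube $U\subset\XC$ around $X$. We shrink $U$ when necessary.

\section{Null Geodesics and Algebraic Leaves}\label{nullsec}
In this section $X$, $\Ho$, $\W$, $\Pi$ and $x$ are as in Theorem \ref{local}. The ranks of $\Ho$ and $\W$ are $m\geq3$ and $r$. We extend all objects holomorphically to a small neighborhood of $x$ in $\XC$, on which the metric is nondegenerate on $\Ho$. Equation \eqref{umbeq} persists there by analytic continuation.

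\subsection{Horizontal null geodesics}
\begin{lem}\label{stay}
A complex geodesic whose initial velocity is a nonzero null vector of $\Ho$ remains tangent to $\Ho$ for small time.
\end{lem}
\begin{proof}
Let $v_1,\dots,v_{n-m}$ be a holomorphic frame of $\Ho^\perp$. The nonzero null vectors of $\Ho$ form the submanifold of $T\XC$ cut out by the independent equations
\[
\langle w,w\rangle=0,\qquad\langle v_j,w\rangle=0.
\]
The geodesic spray annihilates the first function and sends the others to $\langle\nabla_wv_j,w\rangle$. By \eqref{umbeq}, these vanish on the submanifold. So the spray is tangent to it.
\end{proof}

\subsection{Propagation of algebraicity}
A holomorphic germ is \textit{Nash} if it is algebraic over the field of rational functions. Nash germs are stable under algebraic operations, differentiation and composition. By the Jacobian criterion for algebraic independence, the image of a Nash map germ of generic rank $\rho$ lies in an algebraic variety of dimension $\rho$.

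We use $n$ linear functions on $V$ as coordinates on $\XC$ near $x$. Regular functions on $\XC$, and the coefficients of the metric, are Nash in these coordinates.

Consider a holomorphic germ $F(a;y)$ at the origin, with \textit{parameters} $a$ and \textit{variables} $y$. We call it \textit{formally Nash} if each of its Taylor coefficients in $y$ at $y=0$ is a Nash germ in $a$. By the chain rule, the following operations preserve this class:
\begin{enumerate}
\item differentiation, and applying a Nash germ to finitely many formally Nash germs;
\item substituting $y=\eta(a;y')$, where $\eta$ is formally Nash and $\eta(a;0)=0$;
\item inverting such a substitution, when $\partial\eta/\partial y'$ is invertible at the origin.
\end{enumerate}
Indeed, in each case a Taylor coefficient of the result is obtained from finitely many Taylor coefficients of the data by differentiation and Nash operations.

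\begin{defi}
A Nash germ $\sigma:(\C^j,0)\to(\XC,x)$ is tame if $\Pi(\sigma(a)+y)$ is formally Nash.
\end{defi}

In other words, all derivatives of $\Pi$ are Nash along $\sigma$. The constant germ, with $j=0$, is tame.

Choose constant vectors $u_1,\dots,u_m$ forming an orthonormal basis of $\Ho_x$. The Gram--Schmidt process applied to $\Pi(z)u_i$ gives an orthonormal frame $e_1(z),\dots,e_m(z)$ of $\Ho$ which is a Nash function of $(z,\Pi(z))$. Let
\[
Q=\Bigl\{\zeta\in\C^m\setminus\{0\}:\sum\zeta_i^2=0\Bigr\},
\]
and for $\zeta\in Q$ put
\[
E_\zeta(z)=\sum\zeta_ie_i(z),\qquad\Phi_{t,\zeta}(z)=\exp_z\bigl(tE_\zeta(z)\bigr).
\]
By Lemma \ref{nullalg}, $\Phi_{t,\zeta}(z)$ is a Nash function of $(t,\zeta,z,\Pi(z))$.

\begin{prop}\label{step}
If $\sigma$ is tame and $\zeta_0\in Q$, then $\sigma'(a,t)=\Phi_{t,\zeta_0}(\sigma(a))$ is tame.
\end{prop}
\begin{proof}
Let $\zeta(\delta)$, $\delta\in\C^{m-1}$, be a local Nash parametrization of $Q$ with $\zeta(0)=\zeta_0$. The germ
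\[
\Theta(a,t;y,\delta)=\Phi_{t,\zeta(\delta)}(\sigma(a)+y)
\]
is formally Nash, with parameters $(a,t)$ and variables $(y,\delta)$. In particular, its constant term $\sigma'$ is Nash.

The substitution $(y,\delta)\mapsto(\Theta-\sigma',\delta)$ fixes the origin and is the identity when $t=0$. So it has a formally Nash inverse $(y',\delta)\mapsto(\eta(a,t;y',\delta),\delta)$. Therefore
\[
F(a,t;y',\delta)=(\partial_t\Theta)\bigl(a,t;\eta(a,t;y',\delta),\delta\bigr)
\]
is formally Nash.

The vector $F$ is the velocity, at the point $\sigma'(a,t)+y'$, of a geodesic which started with a null vector of $\Ho$. By Lemma \ref{stay},
\[
F(a,t;y',\delta)\in\Ho_{\sigma'(a,t)+y'}.
\]
The space on the right does not depend on $\delta$. So it also contains all $\delta$-derivatives of $F$.

Since $m\geq3$, the cone $Q$ is irreducible and spans $\C^m$. Hence no open piece of $Q$ lies in a hyperplane, and there are multi-indices $\beta_1,\dots,\beta_m$ for which the vectors $\partial^{\beta_i}\zeta(0)$ form a basis. Put $F_i=\partial_\delta^{\beta_i}F|_{\delta=0}$. When $t=0$ we have $F=E_{\zeta(\delta)}(\sigma(a)+y')$. Thus $F_1,\dots,F_m$ are independent at the origin, and they form a basis of $\Ho_{\sigma'(a,t)+y'}$ nearby.

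If $(A^{ij})$ is the inverse of the matrix $(\langle F_i,F_j\rangle)$, then
\[
\Pi(\sigma'(a,t)+y')=\sum_{i,j}A^{ij}\langle F_i,\cdot\rangle F_j.
\]
The right-hand side is formally Nash.
\end{proof}

\subsection{Chains of null geodesics}
\begin{proof}[Proof of Theorem \ref{local}]
A \textit{chain} is a germ at the origin of the form
\[
\sigma(t_1,\dots,t_j)=\Phi_{t_j,\zeta_j}\circ\dots\circ\Phi_{t_1,\zeta_1}(x),\qquad\zeta_1,\dots,\zeta_j\in Q.
\]
Every chain is tame by Proposition \ref{step}. By Lemma \ref{stay}, its image lies in the complex plaque $W$ of $\W$ through $x$.

Choose a chain $\sigma$ whose generic rank $\rho$ is largest. Then $\rho\leq r$. Let $\zeta$ run through a basis of $\C^m$ contained in $Q$. At $t=0$, the differential of the longer chain $\Phi_{t,\zeta}(\sigma(a))$ has image
\[
\operatorname{im}d\sigma_a+\C E_\zeta(\sigma(a)).
\]
By maximality, $\Ho_{\sigma(a)}\subset\operatorname{im}d\sigma_a$ for all small $a$ at which $\sigma$ has rank $\rho$. Near such an $a$, the image of $\sigma$ is a $\rho$-dimensional submanifold $Z$. All sections of $\Ho$ are tangent to $Z$, and hence so are their iterated brackets. Thus $\rho=r$, and $Z$ is open in $W$.

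Both $\sigma$ and $\Pi\circ\sigma$, the latter with values in the total space of $\operatorname{End}(T\XC)$, are Nash of generic rank $r$. So $Z$ and the graph of $\Pi$ over $Z$ lie in algebraic varieties of dimension $r$. By the identity theorem, the same varieties contain $W$ and the graph of $\Pi$ over $W$.
\end{proof}

\section{Foliations with Algebraic Leaves}\label{globalsec}
In this section we prove Theorem \ref{global}. Suppose that $\W$ is a $\Gamma$-invariant analytic foliation of $X$ of rank $r$, with $0<r<n$, and that all its plaques in a nonempty open set $O$ of regular points are algebraic. Put $\ell=n-r$.

\subsection{The space of leaves}
For $x\in O$, let $W_x$ be the Zariski closure of the plaque through $x$ in the projective completion $\mathbb P$ of $V$. There are only countably many Hilbert polynomials. By Baire's theorem, there is a nonmeager set $S\subset O$ on which $W_x$ has a fixed Hilbert polynomial, of degree $r$. Let $\Hilb$ be the corresponding Hilbert scheme of $\mathbb P$.

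Let $R$ be the space of polynomials on $V$ of degree at most $D$, which we identify with forms of degree $D$ on $\mathbb P$. By Grothendieck's construction \cite{Gro}, we can fix $D$ so large that the following hold. Each subscheme in $\Hilb$ is cut out by the elements of $R$ vanishing on it. Sending the subscheme to this subspace embeds $\Hilb$ as a closed subscheme of a Grassmannian $\mathbb G$ of subspaces of $R$.

For any regular $x\in X$, let $I(x)\subset R$ consist of the polynomials which vanish on the plaque through $x$.

\begin{lem}\label{leafmap}
There is a $\Gamma$-equivariant meromorphic map $f:U\dashrightarrow\Hilb$ which equals $I$ on an open dense subset of $X$. If $\mathcal X\subset U\times\Hilb$ is its closed graph, then every nonempty fiber of the projection $q:\mathcal X\to\Hilb$ has pure dimension $r$.
\end{lem}
\begin{proof}
Let $Y_1,\dots,Y_r$ be a frame of $\W$. Where it is independent, $I(x)$ is the common kernel of the functionals
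\[
P\mapsto(Y_{i_1}\cdots Y_{i_j}P)(x),\qquad j\geq0.
\]
Choose a largest collection of them whose exterior product is not identically zero. This product is real-analytic on the whole domain of the frame. It gives Pl\"ucker coordinates for $I(x)$ outside a proper analytic subset. These local formulas agree on overlaps and define an equivariant meromorphic map $f:U\dashrightarrow\mathbb G$.

The equations of $\Hilb$ hold for $f$ on a nonmeager subset of $O$, so they hold identically. By analytic continuation from $X$, the map $f$ is constant along the complex plaques, and $P(z)=0$ whenever $(z,c)\in\mathcal X$ and $P\in c$.

The second fact places each fiber of $q$ inside a subscheme of dimension $r$. The first shows that the local fiber dimension is at least $r$ on a dense subset of $\mathcal X$, and hence everywhere by upper semicontinuity.
\end{proof}

The space $\mathcal X$ is irreducible of dimension $n$. Let $U'\subset U$ be the connected open dense set on which $f$ is holomorphic of rank $\ell$.

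We use Remmert's rank theorem \cite[Chapter V]{Lo}: if a holomorphic map on a space of pure dimension $n$ has all nonempty fibers of pure dimension $r$, then each point has arbitrarily small open neighborhoods whose images are locally analytic sets of pure dimension $n-r$. We call such neighborhoods in $\mathcal X$ \textit{good}.

Next we resolve the real singularities of $f$. After removing common factors, the real Pl\"ucker coordinates above generate a coherent ideal sheaf on $M$. By principalization of ideals \cite{Hi, BM}, a finite composition of real-analytic blow-ups with smooth centers makes this ideal locally principal. Call the composition $\pi:\widehat M\to M$. Then $\widehat M$ is a closed manifold and $\pi$ is a diffeomorphism over an open dense set. In particular,
\begin{equation}\label{deg}
\deg\pi=1\pmod2.
\end{equation}
On the $\Gamma$-cover $\widehat X=\widehat M\times_MX$, the map $f$ becomes an equivariant real-analytic map
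\[
\hat f:\widehat X\to\Hilb.
\]
We also write $\pi$ for the proper map $\widehat X\to X$. By continuity, $(\pi,\hat f)$ takes values in $\mathcal X$, and $d\hat f$ has rank at most $\ell$ everywhere.

\subsection{A noncompact fiber}
\begin{lem}\label{noncompact}
Some fiber of $\hat f$ has a noncompact connected component.
\end{lem}
\begin{proof}
Suppose that all components are compact. Let $Z$ be a component of $\hat f^{-1}(c)$. Analytic sets are locally connected, so $Z$ has a relatively compact open neighborhood $A$ with $c\notin\hat f(\partial A)$. Choose a smooth function $\chi\geq0$ on $\mathbb G$ which is positive at $c$ and vanishes near $\hat f(\partial A)$. The function equal to $\chi\circ\hat f$ on $A$ and to $0$ elsewhere is smooth, compactly supported and positive on $Z$.

Since $\widehat M$ is compact, a finite sum $\psi$ of such functions satisfies
\[
\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}p)>0\quad\text{for all }p\in\widehat X,\qquad\ker d\hat f\subset\ker d\psi.
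\]
Fix $o\in X$, and let $b(p)\in X$ be the point minimizing
\[
x\mapsto\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}p)\operatorname{dist}(x,\gamma o)^2.
\]
The sum is locally finite in $p$. As a function of $x$, it is proper with positive definite Hessian. So $b:\widehat X\to X$ is well defined, smooth and equivariant.

The kernel of $d\hat f$ is $\Gamma$-invariant, so it annihilates all the weights $\psi(\gamma^{-1}p)$. Hence $b$ has rank at most $\ell<n$. By Sard's theorem, the induced map $\widehat M\to M$ is not surjective. But moving along geodesics gives an equivariant homotopy from $b$ to $\pi$. This contradicts \eqref{deg}.
\end{proof}

For $p\in\widehat X$, let $L_p$ be the smallest complex analytic germ at $\hat f(p)$ in $\mathbb G$ which contains the image of the germ of $\widehat X$ at $p$. We have $L_{\gamma p}=\gamma L_p$ for $\gamma\in\Gamma$.

\begin{lem}\label{germ}
The germ $L_p$ is irreducible of dimension $\ell$, and it is contained in the image under $q$ of every neighborhood of $(\pi(p),\hat f(p))$ in $\mathcal X$. It is constant as $p$ moves in a connected component of a fiber of $\hat f$.
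\end{lem}
\begin{proof}
The ideal of $L_p$ is the kernel of the pullback to the ring of complex-valued real-analytic germs at $p$. This ring is a domain, so $L_p$ is irreducible. By minimality, $L_p$ lies in the image of every good neighborhood of $(\pi(p),\hat f(p))$. Thus $\dim L_p\leq\ell$.

Points of $\widehat X$ at which $\pi$ is a local diffeomorphism into $X\cap U'$ accumulate at $p$. Near the images of such points, the identity theorem shows that a representative of $L_p$ contains the image under $f$ of an open subset of $U'$. So $\dim L_p=\ell$.

If $p'$ is near $p$ and $\hat f(p')=\hat f(p)$, then $L_{p'}\subset L_p$. Both germs are irreducible of dimension $\ell$, so they are equal.
\end{proof}

\subsection{Symmetries of the space of leaves}
Here \textit{definable} refers to the o-minimal structure $\R_{\rm an}$; see \cite{DM}. We use the following facts. Semialgebraic sets and compact semianalytic sets are definable. Definable sets are stable under products, Boolean operations and projections. Each definable set is a finite union of definable $C^1$ cells. In a definable family, the set of parameters whose fiber has a given dimension is definable.

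Each $\xi\in\g$ induces a holomorphic vector field on $\mathbb G$. Define the linear subspace
\[
\mathfrak s=\{\xi\in\g:\xi(f(z))\in\operatorname{im}df_z\text{ for all }z\in U'\}.
\]

\begin{prop}\label{sym}
We have $\mathfrak s=\g$.
\end{prop}
\begin{proof}
The subspace $\mathfrak s$ is invariant under $\operatorname{Ad}\Gamma$, so it is an ideal by Borel density. It suffices to show that $\mathfrak s\neq0$.

Choose a compact set $B_0\subset X$ with $\Gamma B_0=X$, and a compact semialgebraic neighborhood $B$ of $B_0$ in $U$. The set
\[
L=q\bigl(\mathcal X\cap(B\times\Hilb)\bigr)
\]
is definable. It is covered by the images of finitely many good neighborhoods, so $\dim_\R L\leq2\ell$. By Lemma \ref{germ}, it contains the germ $L_p$ whenever $\pi(p)\in B_0$. The group $G$ and its action on $\mathbb G$ are semialgebraic. Therefore
\[
\Sigma=\{g\in G:\dim_\R(L\cap g^{-1}L)=2\ell\}
\]
is definable.

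We claim that $\Sigma$ is infinite. Let $Z$ be a noncompact component from Lemma \ref{noncompact}, translated so that it contains a point $p_0$ over $B_0$. Since $Z$ is closed and $\pi$ is proper, there are infinitely many $\gamma\in\Gamma$ for which some $p\in Z$ has $\pi(\gamma p)\in B_0$. For each of them, Lemma \ref{germ} gives
\[
L_{p_0}\subset L\qquad\text{and}\qquad\gamma L_{p_0}=\gamma L_p=L_{\gamma p}\subset L.
\]
Thus $\gamma\in\Sigma$, which proves the claim.

Being infinite and definable, $\Sigma$ contains a definable $C^1$ arc $g(s)$, $s\in J$, with nonzero velocity. The definable set
\[
\{(s,c)\in J\times L:g(s)c\in L\}
\]
has dimension $2\ell+1$. Decompose $L$ into $C^1$ cells. There are then cells $A,A'$ of dimension $2\ell$, and nonempty open sets $J_0\subset J$ and $A_0\subset A$, with $g(s)A_0\subset A'$ for all $s\in J_0$. Fix $s_0\in J_0$. The nonzero element
\[
\xi=g'(s_0)g(s_0)^{-1}\in\g
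\]
is tangent to the $2\ell$-dimensional manifold $T=g(s_0)A_0$, which is open in $A'$.

Since $T$ is covered by the images of finitely many good neighborhoods, a nonempty open part of $T$ is open in the smooth locus of one of these images. Its preimage in that good neighborhood is a nonempty open subset of $\mathcal X$. Hence $f$ maps a nonempty open subset of $U'$ submersively to $T$. On this subset $\xi(f(z))\in\operatorname{im}df_z$. The condition is holomorphic and $U'$ is connected, so $\xi\in\mathfrak s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Choose $x\in S\cap U'$ with $f(x)=I(x)$. Moving $x$ slightly along its plaque changes neither $f(x)$ nor $W_x$, so we may assume that $x$ is a smooth point of $W_x$. Then
\begin{equation}\label{tangent}
\W_x\otimes\C=\{v\in T_x\XC:dP(v)=0\text{ for all }P\in I(x)\}.
\end{equation}
Let $\xi$ belong to the Lie algebra of $K_x$. By Proposition \ref{sym}, there is $v\in T_x\XC$ with $\xi(f(x))=df_x(v)$. Both sides lie in $\operatorname{Hom}(I(x),R/I(x))$. We apply them to $P\in I(x)$ and evaluate at $x$, which is well defined on $R/I(x)$.

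The left-hand side gives $-(\xi P)(x)=0$, because $\xi$ vanishes at $x$. For the right-hand side, choose a holomorphic family $P_z\in f(z)$ with $P_x=P$. Differentiating $P_z(z)=0$ shows that the result is $-dP(v)$.

By \eqref{tangent}, the vector $v$ is tangent to the plaque. Therefore $\xi(f(x))=df_x(v)=0$. So $K_x$ preserves $I(x)$, and it preserves $\W_x$ by \eqref{tangent} again. Since $0<r<n$, this contradicts the irreducibility of $T_xX$.
\end{proof}

\section{Main Theorem and the Proof}
\subsection{Umbilical distributions on closed manifolds}
\begin{proof}[Proof of Theorem \ref{umb}]
Suppose that $\Ho$ is such a distribution, and lift it to $X$. Let $\W$ be the foliation which it generates, of rank $r\geq m$. By Theorem \ref{local}, the plaques of $\W$ are algebraic wherever $\Ho$ and $\W$ are regular. Theorem \ref{global} then forces $r=n$.

Theorem \ref{local} now says that the graph of $\Pi$ over some open set lies in an algebraic variety of dimension $n$. Since $\Pi$ is meromorphic on the connected set $U$, the equations of this variety hold over all regular points of $X$. So the Zariski closure
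\[
\mathcal Z\subset\operatorname{End}(T\XC)
\]
of the graph of $\Pi$ over the regular set has dimension $n$. It is $\Gamma$-invariant, and hence $G_\C$-invariant by Borel density.

As $G_\C$ is transitive on $\XC$, all fibers of $\mathcal Z\to\XC$ are finite. For a regular point $x\in X$, the connected group $K_x$ therefore fixes $\Pi(x)$. Its image $\Ho_x$ is a proper nonzero invariant subspace of $T_xX$, a contradiction.
\end{proof}

\subsection{Harmonic morphisms on closed manifolds}
We can now finish the proof of

\textbf{Theorem \ref{main}.} \textit{Let $M$ be a closed rank one manifold and let $N$ be a smooth Riemannian manifold of dimension at least $3$. Every nonconstant harmonic morphism $M\to N$ is a finite covering with constant dilation.}

\begin{proof}
By Lemma \ref{horiz}, the horizontal spaces form an umbilical analytic distribution of rank $m=\dim N$, with $3\leq m\leq n$. Theorem \ref{umb} gives $m=n$. In equal dimensions at least $3$, a nonconstant harmonic morphism has constant nonzero dilation \cite{Fu}. After rescaling $N$, it is a local isometry from a closed manifold, and so it is a finite covering.
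\end{proof}

\begin{proof}[Proof of Corollary \ref{conf}]
The normal distribution of a real-analytic conformal foliation is analytic and umbilical, so Theorem \ref{umb} gives the first assertion. For the second, apply Lemma \ref{horiz} to the conformal metric. The resulting distribution is also umbilical for the rank one metric, and Theorem \ref{umb} applies again.
\end{proof}

\section{Sharpness of the Hypotheses and Further Questions}
\subsection{Four examples}
\begin{enumerate}
\item \textit{The obstruction is global.} In the upper half-space model of $\mathbb H^n$, the projection to $m\leq n-1$ of the horizontal coordinates is a harmonic morphism onto $\R^m$.

\item \textit{The curvature matters.} The Hopf fibration $S^7\to S^4$ is a harmonic morphism. So is the projection from a product of two closed hyperbolic manifolds to a factor. Thus Theorem \ref{main} fails for compact type and for reducible quotients.

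\item \textit{The bound $m\geq3$ in Theorem \ref{umb} is optimal.} Every line field is umbilical. For rank $2$, take a closed complex hyperbolic manifold of complex dimension at least $2$. It is projective, so it has a nonconstant meromorphic function, locally $P_1/P_2$. The real and imaginary parts of $P_2\nabla P_1-P_1\nabla P_2$ define an analytic distribution of rank $2$. It is umbilical, since holomorphic functions are horizontally weakly conformal.

\item \textit{Analyticity at the singular points is needed.} In a closed real hyperbolic manifold of dimension at least $4$, choose disjoint embedded open balls with dense union, and foliate each punctured ball by concentric spheres. This gives an umbilical real-analytic foliation with algebraic leaves on an open dense set.
\end{enumerate}

\subsection{Questions}
Compactness enters through \eqref{deg} and through the definability of $L$. Our argument gives no control of leaves which escape into a cusp.

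\begin{question}
Does Theorem \ref{main} hold for noncompact rank one manifolds of finite volume, with ``covering'' in place of ``finite covering''?
\end{question}

The rank one hypothesis enters only through Lemma \ref{nullalg}. In higher rank, a null vector need not be nilpotent, and its geodesic need not be algebraic.

\begin{question}
Does Theorem \ref{main} hold for closed quotients of irreducible symmetric spaces of noncompact type and higher rank? Does it hold for closed manifolds of variable negative curvature?
\end{question}

\end{document}
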